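\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Cox}{\hfill$\Box$\bigskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\ti}{\mathrm{ti}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\vv}{\mathbf v}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Synchronization for discrete nearest-neighbor rotators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Maes and Shlosman conjectured that the driven $q$-state clock model on $\Z^3$ has a continuum of rotating states at low temperature, for all large $q$ and every positive drift. We prove this statement, in all dimensions $d\geq3$, for explicit nearest-neighbor jump rates which differ from theirs by a factor $1+O(q^{-2})$. The rotating states are the pure phases of a nearest-neighbor clock model, and these phases form a circle although the spins take finitely many values. The dynamics has a unique translation-invariant stationary measure, and every translation-invariant initial measure is attracted to the mixtures of rotating states.

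We discretize a model of continuous rotators by sampling its densities. Unlike coarse-graining, this preserves the range of the interaction. The method also gives a nearest-neighbor Hamiltonian with finitely many spin values which has a circle of pure phases at every low temperature.
\end{abstract}

\section{Introduction}

Ferromagnetic rotators on $\Z^d$, $d\geq3$, order at low temperature, and the direction of their magnetization is arbitrary \cite{FSS76}. A constant torque applied to every spin moves the system around this circle of phases. The result is a macroscopic oscillation which survives the noise forever. The mechanism seems to need a continuous symmetry: if the spins may only point in $q$ directions, one expects $q$ ordered phases, separated by barriers which a weak torque does not overcome.

Maes and Shlosman \cite{MS} proposed that discrete rotators synchronize nevertheless. They considered the nearest-neighbor $q$-state clock model on $\Z^3$ with a jump dynamics that is biased in one direction. Their Conjecture~5 states that for large inverse temperature $\beta$, all $q\geq q(\beta)$ and \emph{every} positive drift there is a continuum of rotating states. They also predicted that the stationary measure is unique and is the time average of these states (Conjecture~6). Finally they guessed that a rotating state might, at each instant, be a pure phase of the equilibrium model. This would require a continuum of pure phases. Such a continuum is sometimes quoted as known, but it appears in \cite{MS} as a conjecture, attributed to \cite{EKO11}. For the cosine interaction it is excluded by Pfister's results \cite{Pf82} whenever the pressure is differentiable.

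This picture has been established for other models. Van Enter, K\"ulske and Opoku \cite{EKO11} coarse-grained the XY model into $q$ arcs. They obtained a discrete model with a continuum of pure phases and a many-body interaction of infinite range. Jahnel and K\"ulske \cite{JK12} constructed an interacting particle system, again of infinite range, which rotates these phases. In \cite{JK13} they analyzed its mean-field version and proved that the periodic orbit is attractive. Long-range examples in dimensions one and two are given in \cite{JKo24}, while finite-range systems on $\Z$ have no non-trivial periodic orbits \cite{Mo95,RV96}. The introduction of \cite{JK13} raises two questions for the lattice. Does a rotation dynamics with nearest-neighbor interaction show the same behavior? And what do trajectories off the orbit do?

We show that the picture of Maes and Shlosman is realized by a nearest-neighbor clock model, with rates that agree with theirs up to second order in the angle $2\pi/q$. We replace the Boltzmann weight $e^{\beta\cos\theta}$ by its Euler approximation $(1+\frac\beta n\cos\theta)^n$. Then all marginal densities of all Gibbs measures are trigonometric polynomials of bounded degree in each spin, and nothing is lost by evaluating them on a sufficiently fine grid. The Gibbs measures of the clock model therefore inherit an action of the full circle group. We find nearest-neighbor rates which implement this action, and we determine all translation-invariant phases and the attractor.

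Our results on long-time behavior concern translation-invariant measures. For the literal rates of \cite{MS} we prove coherent rotation during $o(q^2)$ revolutions, and we show that the evolution cannot stay within the equilibrium phases. Whether rotation persists forever for those rates is not decided here.

The rest of the introduction contains the definitions and statements. The proofs follow in the later sections.

\subsection{Model and Main Results}

Let $d\geq2$ and $S^1=\R/2\pi\Z$, with normalized Lebesgue measure $\alpha$. Put $h=2\pi/q$ and $\Z_q=\{0,h,\dots,(q-1)h\}\subset S^1$. For $\sigma\in\Z_q^{\Z^d}$ let $\sigma^{x,\pm}$ be the configuration in which $\sigma_x$ is replaced by $\sigma_x\pm h$. We study generators
$$L=\sum_{x\in\Z^d}L_x,\qquad L_xf(\sigma)=\sum_\pm c_x^\pm(\sigma)\bigl(f(\sigma^{x,\pm})-f(\sigma)\bigr).$$
The rates of Maes and Shlosman are
\begin{equation}\label{MSrates}
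\bar c_x^\pm(\sigma)=p_\pm\exp\Bigl(\frac\beta2\sum_{y\sim x}\bigl[\cos(\sigma_x\pm h-\sigma_y)-\cos(\sigma_x-\sigma_y)\bigr]\Bigr),\qquad p_+>p_->0.
\end{equation}
We write $\omega=h(p_+-p_-)$ for the angular velocity of a free spin. A \emph{pure phase} is an extremal element of the set of translation-invariant Gibbs measures, or equivalently an ergodic Gibbs measure. Every translation-invariant Gibbs measure is a unique mixture of pure phases \cite[Chapter 14]{Ge11}.

\begin{thm}\label{Main}
Let $d\geq3$. There is $\beta_0=\beta_0(d)$ such that for every $\beta\geq\beta_0$ there are constants $q_0$ and $C$, depending only on $d$ and $\beta$, with the following property. For all $q\geq q_0$ and all $p_+>p_->0$, the nearest-neighbor rates $c_x^\pm$ defined in \eqref{rates} satisfy
$$\bigl|c_x^\pm(\sigma)/\bar c_x^\pm(\sigma)-1\bigr|\leq Cq^{-2},$$
and the following holds for their semigroup $(P_t)_{t\geq0}$.
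\begin{enumerate}
\item There are translation-invariant measures $\nu_\psi$, $\psi\in S^1$, and $m\geq\frac12$ such that
$$\nu_\psi(e^{i\sigma_0})=me^{i\psi}\qquad\text{and}\qquad\nu_\psi P_t=\nu_{\psi+\omega t}\quad\text{for all }t\geq0.$$
\item The $\nu_\psi$ are exactly the pure phases of a $q$-state clock model with nearest-neighbor pair potential $-\beta\cos(\sigma_x-\sigma_y)+O(q^{-1})$.
\item The only translation-invariant stationary measure is $\int\nu_\psi\,\alpha(d\psi)$.
\item For every translation-invariant $\nu$, all limit points of $\nu P_t$ as $t\to\infty$ are mixtures of the $\nu_\psi$.
\end{enumerate}
\end{thm}

The interaction enters \eqref{MSrates} at order $q^{-1}$, so the correction is small compared with the interaction. We now describe the steps leading to this theorem. They apply at all temperatures.

\subsubsection{Polynomial rotators and discretization by sampling}

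Fix an integer $n\geq2$ and $0<\beta<n$, and put
\begin{equation}\label{weight}
w(\theta)=(1+a\cos\theta)^n,\qquad a=\beta/n\in(0,1).
\end{equation}
The \emph{rotator model} has spins $\theta_x\in S^1$, a priori measure $\alpha$ and weight $w(\theta_x-\theta_y)$ on each nearest-neighbor bond. We denote its Gibbs measures by $\GG$ and the translation-invariant ones by $\GG_\ti$. The joint rotation $R_\psi$ of all spins by $\psi$ acts on both sets.

Call a finite family of angles $(\vartheta_s)_{s\in\cA}$, with repetitions allowed, \emph{exact} if
\begin{equation}\label{exact}
\sum_{s\in\cA}e^{ik\vartheta_s}=0\qquad\text{for }1\leq k\leq4dn.
\end{equation}
The main example is $\Z_q$ with $q>4dn$. The \emph{discrete model} has spins $\sigma_x\in\cA$, uniform a priori measure and bond weights $w(\vartheta_{\sigma_x}-\vartheta_{\sigma_y})$. Its sets of Gibbs measures are denoted by $\GG'$ and $\GG'_\ti$. In the argument of a function of angles we write $\sigma_x$ for $\vartheta_{\sigma_x}$. For finite $\Lambda\subset\Z^d$ let $\TT_\Lambda$ be the space of trigonometric polynomials in $(\theta_x)_{x\in\Lambda}$ of degree at most $2dn$ in each variable.

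\begin{prop}\label{Sampling}
For $\mu\in\GG$, the marginal of $\mu$ in $\Lambda$ has a density $\rho^\mu_\Lambda\in\TT_\Lambda$ with respect to $\alpha^{\otimes\Lambda}$. For every exact family, the formula
\begin{equation}\label{Tdef}
T\mu(\sigma_\Lambda)=|\cA|^{-|\Lambda|}\rho^\mu_\Lambda(\sigma_\Lambda)
\end{equation}
defines an affine homeomorphism $T:\GG\to\GG'$ which commutes with translations. Moreover $T\mu(F)=\mu(F)$ for all $F\in\TT_\Lambda$.
\end{prop}

\subsubsection{A circle of pure phases}

Proposition \ref{Sampling} reduces the phase diagram of the discrete model to that of the rotator model. For the XY model one would now use Ginibre's inequalities and Gaussian domination, as in \cite{FP83,FSS76}. Those arguments do not cover the weight \eqref{weight}, so we give a direct proof of what we need.

\begin{thm}\label{Phases}
Let $d\geq2$, $n\geq2$ and $0<\beta<n$. The rotator model has a pure phase $\mu_0$ with $m:=\mu_0(e^{i\theta_0})\geq0$ such that, for every exact family, the pure phases of the discrete model are exactly the measures
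$$\nu_\psi=TR_\psi\mu_0,\qquad\psi\in S^1.$$
They satisfy $\nu_\psi(e^{i\sigma_0})=me^{i\psi}$.
\begin{enumerate}
\item If $m=0$, they all coincide. This is the case for $d=2$.
\item If $m>0$, they are distinct and $\sum_x|\nu_0(\sin\sigma_0\sin\sigma_x)|=\infty$.
\item If $d\geq3$, there is $\beta_0(d)\geq1$ such that $m\geq\frac12$ whenever $\beta_0(d)\leq\beta<n$.
\end{enumerate}
\end{thm}

Since $\nu_0(\sin\sigma_x)=0$, the second statement says that the ordered phases are massless, in line with Conjecture~2 of \cite{MS}.

The potential $-\log w$ is not linear in $\beta$. One might therefore suspect that, for a fixed Hamiltonian, a continuum of phases can only appear at special temperatures. This is not the case.

\begin{thm}\label{LowT}
For every $d\geq3$ there is a translation-invariant nearest-neighbor pair Hamiltonian on $\Z^d$, with finitely many spin values and finite interaction energies, whose pure phases form a topological circle at every inverse temperature $\gamma\in[1,\infty)$.
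\end{thm}

\subsubsection{Jump rates and equivariance of the sampling map}

For the dynamics we take $\cA=\Z_q$ and $n=\lfloor(q-1)/(4d)\rfloor$. Given the neighbors of $x$, define the trigonometric polynomials
$$g_x(s)=\prod_{y\sim x}w(s-\sigma_y)=\sum_{|k|\leq2dn}\hat g_x(k)e^{iks},\qquad J_x(s)=\sum_{|k|\leq2dn}\frac{kh/2}{\sin(kh/2)}\,\hat g_x(k)e^{iks},$$
where the quotient equals $1$ for $k=0$. Our rates are
\begin{equation}\label{rates}
c_x^\pm(\sigma)=p_\pm\,\frac{J_x(\sigma_x\pm h/2)}{g_x(\sigma_x)}.
\end{equation}
They are translation-invariant, invariant under $\Z_q$, and depend only on the spins at $x$ and its neighbors. Note that $g_x(s)$ is the average of $J_x$ over the arc of length $h$ centered at $s$. So \eqref{rates} is the value of a function at the end of an arc divided by its average over the arc, like the rates in \cite{JK12,JK13}.

\begin{prop}\label{Rates}
For every $\beta>0$ there are $q_0$ and $C$, depending only on $d$ and $\beta$, such that for $q\geq q_0$ we have $n\geq\max(2,2\beta)$, the rates \eqref{rates} are positive, and
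$$\bigl|\log(c_x^\pm/\bar c_x^\pm)\bigr|\leq Cq^{-2}\leq\tfrac14.$$
\end{prop}

\begin{thm}\label{Equivariance}
Let $\beta>0$ and $q\geq q_0$. Then $(T\mu)P_t=TR_{\omega t}\mu$ for all $\mu\in\GG$ and $t\geq0$. In other words, the following diagram commutes:
$$\begin{CD}
\GG @>{\mu\,\mapsto\,R_{\omega t}\mu}>> \GG\\
@V{T}VV @VV{T}V\\
\GG' @>{\nu\,\mapsto\,\nu P_t}>> \GG'
\end{CD}$$
\end{thm}

\subsubsection{Properties of the flow: Attractivity}

As in the mean-field model, the free energy serves as a Lyapunov function.

\begin{thm}\label{Attract}
Let $\beta>0$ and $q\geq q_0$. For every translation-invariant $\nu$, all limit points of $\nu P_t$ as $t\to\infty$ belong to $\GG'_\ti$. The measure $\bar\nu=\int\nu_\psi\,\alpha(d\psi)$ is the only translation-invariant stationary measure.
\end{thm}

This gives a dichotomy. If $m=0$, in particular for $d=2$, every translation-invariant measure converges to $\bar\nu$. If $m>0$, the spins synchronize from every translation-invariant initial measure, in the sense that $\nu P_t(\cos(\sigma_0-\sigma_x))$ converges to a function of $x$ with spatial mean $m^2$. Mixtures cannot be removed from the attractor, since a $\Z_q$-invariant measure remains $\Z_q$-invariant.

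\subsubsection{Properties of the flow: The uncorrected rates}

Let $(\bar P_t)_{t\geq0}$ be the semigroup of \eqref{MSrates}. By the \emph{cosine model} we mean the clock model with weights $e^{\beta\cos(\sigma_x-\sigma_y)}$. For $d\geq3$ and large $\beta$ it has magnetized phases for all $q$, see \cite{FILS78} and \cite[Theorem 1]{MS}.

\begin{thm}\label{Uncorrected}
Let $\beta>0$ and $q\geq q_0$.
\begin{enumerate}
\item There is $C=C(d,\beta)$ such that for every translation-invariant Gibbs measure $\nu$ of the cosine model and all $t\geq0$,
$$\bigl|\nu\bar P_t(e^{i\sigma_0})-e^{i\omega t}\nu(e^{i\sigma_0})\bigr|\leq C\sqrt{p_+t/q^3}.$$
\item No trajectory $\nu\bar P_t$ consists of Gibbs measures of the cosine model during a time interval of positive length.
\end{enumerate}
\end{thm}

A revolution takes time $q/(p_+-p_-)$. So for fixed $p_\pm$ the first statement covers $o(q^2)$ revolutions. The second shows that the guess of \cite{MS} about rotation through equilibrium phases can only hold after some correction of the model.

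\subsubsection{Outline of the paper}

Section \ref{SecSampling} proves Proposition \ref{Sampling}. In Section \ref{SecPhases} we classify the phases of the rotator model, bound their magnetization, and deduce Theorems \ref{Phases} and \ref{LowT}. Section \ref{SecDynamics} proves Proposition \ref{Rates} and Theorem \ref{Equivariance}, and can be read directly after Section \ref{SecSampling}. Section \ref{SecFlow} contains the free energy estimate and the proofs of Theorems \ref{Attract}, \ref{Main} and \ref{Uncorrected}.

Throughout, $S(\cdot|\cdot)$ is the relative entropy, $\tau_x$ is translation by $x$, and $\partial\Lambda$ is the set of sites of $\Lambda$ with a neighbor outside $\Lambda$.

\section{Discretization by sampling}\label{SecSampling}

It has long been known that polynomial weights can give continuous and discrete spin models the same partition function, see \cite{DMNS81}. Here we use this effect to identify their infinite-volume Gibbs measures. By \eqref{exact}, the average over an exact family agrees with the integral against $\alpha$ for trigonometric polynomials of degree at most $4dn$. This applies, in each variable, to the product of two elements of $\TT_\Lambda$.

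\bigskip\noindent
\textbf{Proof of Proposition \ref{Sampling}: }By the DLR equation,
\begin{equation}\label{marginal}
\rho_\Lambda^\mu(\theta_\Lambda)=\int\mu(d\theta_{\Lambda^c})\,\frac1{Z_\Lambda(\theta_{\Lambda^c})}\prod_{\{x,y\}\cap\Lambda\neq\emptyset}w(\theta_x-\theta_y),
\end{equation}
where the product runs over bonds. Each site lies in $2d$ bonds, so $\rho^\mu_\Lambda$ is a positive element of $\TT_\Lambda$. By exactness, the numbers \eqref{Tdef} form a consistent family of probability distributions, and $T\mu(F)=\mu(F)$ for $F\in\TT_\Lambda$.

Suppose $\Lambda$ contains a set $\Delta$ and all its neighbors. Then \eqref{marginal} is the product of the weights of the bonds meeting $\Delta$, times a function which does not depend on $\theta_\Delta$. Hence under $T\mu$ the law of $\sigma_\Delta$ given $\sigma_{\Lambda\setminus\Delta}$ is the Gibbs kernel of the discrete model. Letting $\Lambda\uparrow\Z^d$ gives $T\mu\in\GG'$.

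The Fourier coefficients of $\rho^\mu_\Lambda$ are expectations of elements of $\TT_\Lambda$. So $T$ is continuous and injective. It is clearly affine and commutes with translations. Since $\GG$ is compact, it remains to prove surjectivity.

Let $\nu\in\GG'$. Draw a configuration of angles from $\nu$ and resample it in a cube $\Lambda$ with the Gibbs kernel of the rotator model. Any limit point $\mu$ of the resulting measures, as $\Lambda\uparrow\Z^d$, belongs to $\GG$. For $\Delta\subset\Lambda$ and $F\in\TT_\Delta$, the continuous and the discrete Gibbs kernel in $\Lambda$ give the same expectation to $F$, because exactness applies to both numerator and denominator. Hence $\mu(F)=\nu(F)$. By the discrete version of \eqref{marginal}, $\nu(\sigma_\Delta)=|\cA|^{-|\Delta|}\tilde\rho(\sigma_\Delta)$ for some real $\tilde\rho\in\TT_\Delta$. For $F=\tilde\rho-\rho^\mu_\Delta$ we get
$$0=\nu(F)-\mu(F)=\int F^2\,d\alpha^{\otimes\Delta}.$$
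Thus $\tilde\rho=\rho_\Delta^\mu$ for all $\Delta$, that is, $\nu=T\mu$.\Cox

\section{Pure phases}\label{SecPhases}

\subsection{Correlation inequalities}

We write
$$\cos\theta_x=\xi_x\cos\phi_x,\qquad\sin\theta_x=\eta_x\sin\phi_x,\qquad\phi_x\in[0,\tfrac\pi2],\quad\xi_x,\eta_x\in\{\pm1\}.$$
For the XY model, monotonicity in these variables was used by Chayes \cite{Ch98}. In our case the signs form an Ashkin--Teller model, and we use a random-cluster representation of the type studied in \cite{PV97}.

Consider a finite graph, possibly with multiple edges, and numbers $A_e,B_e\geq0$ with $A_e+B_e<1$. For $e=\{x,y\}$ put $\xi_e=\xi_x\xi_y$ and $\eta_e=\eta_x\eta_y$. Let
$$Z=\sum_{\xi,\eta}\prod_e(1+A_e\xi_e+B_e\eta_e),$$
and let $\av\cdot$ be the corresponding expectation.

\begin{lem}\label{Signs}
Let $F_1,F_2$ be polynomials in $\xi$ and $G_1,G_2$ polynomials in $\eta$, all with non-negative coefficients. Then
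\begin{equation}\label{GKS}
\av{F_1F_2}\geq\av{F_1}\av{F_2},\qquad\av{G_1G_2}\geq\av{G_1}\av{G_2},\qquad0\leq\av{F_1G_1}\leq\av{F_1}\av{G_1}.
\end{equation}
Moreover $\av{\xi_e}\geq A_e/2$ and $\av{\eta_e}\geq B_e/2$, and for $e\neq f$,
\begin{equation}\label{second}
\partial_{A_e}\partial_{A_f}\log Z\geq0,\qquad\partial_{B_e}\partial_{B_f}\log Z\geq0,\qquad\partial_{A_e}\partial_{B_f}\log Z\leq0.
\end{equation}
\end{lem}

\noindent\textbf{Proof of Lemma \ref{Signs}: }Expand each factor as
$$1+A_e\xi_e+B_e\eta_e=2A_e1_{\xi_e=1}+(1-A_e-B_e)+2B_e1_{\eta_e=1},$$
and label the three terms by $\kappa_e=-1,0,1$. Given $\kappa$, the fields $\xi$ and $\eta$ are independent. The field $\xi$ assigns independent uniform signs to the clusters of $\{\kappa=-1\}$, and $\eta$ does the same for the clusters of $\{\kappa=1\}$.

The weight of $\kappa$ is a product over edges times $2^{k(\{\kappa=-1\})+k(\{\kappa=1\})}$, where $k$ counts clusters. Since $k$ is a supermodular function of the edge set, this weight satisfies the lattice condition on $\{-1,0,1\}^{\text{edges}}$, and the FKG inequality \cite{FKG71} holds. The conditional expectation of a monomial given $\kappa$ is the indicator that it has even degree in each cluster. Hence $\E[F_i|\kappa]$ is non-negative and decreasing, and $\E[G_i|\kappa]$ is non-negative and increasing. Also $\E[F_1F_2|\kappa]\geq\E[F_1|\kappa]\E[F_2|\kappa]$, and likewise for $G_1,G_2$. This proves \eqref{GKS}, and consequently
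\begin{equation}\label{four}
\av{F_1G_1}\av{F_2G_2}\leq\av{F_1F_2}\av{G_1G_2}.
\end{equation}

Let $\av\cdot'$ refer to the graph without $e$. Then
$$\av{\xi_e}=\frac{\av{\xi_e+A_e+B_e\xi_e\eta_e}'}{\av{1+A_e\xi_e+B_e\eta_e}'}\geq\frac{A_e}2,$$
and similarly for $\eta_e$. Now let $\av\cdot''$ refer to the graph without $e$ and $f$, and put $F_e=1+A_e\xi_e$ and $G_e=1+B_e\eta_e$. Since $Z$ is affine in each parameter, the first and third derivative in \eqref{second} are positive multiples of
$$\av{\xi_e\xi_f}''\av{G_eG_f}''-\av{\xi_eG_f}''\av{\xi_fG_e}''\quad\text{and}\quad\av{\xi_e\eta_f}''\av{F_fG_e}''-\av{\xi_eF_f}''\av{\eta_fG_e}''.$$
Their signs follow from \eqref{four}. The second derivative is symmetric to the first.\Cox

We next add continuous bond variables which record information about the signs. Fix $\delta\in(0,1)$ with $a(1+\delta)<1$, and give each bond $b=\{x,y\}$ two variables $u_b,v_b\in[-\delta,\delta]$. Replace $b$ by $n$ parallel edges $e$ with
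$$A_e=a\cos\phi_x\cos\phi_y,\qquad B_e=a\sin\phi_x\sin\phi_y,$$
except that on the first edge $A_e$ is multiplied by $1-u_b$, and on the second edge $B_e$ is multiplied by $1+v_b$. Then $A_e+B_e<1$. The product of $1+A_e\xi_e+B_e\eta_e$ over these $n$ edges is
\begin{equation}\label{Wb}
W_b=w(\theta_x-\theta_y)(1-u_b\chi_b)(1+v_b\chi_b'),
\end{equation}
where
$$\chi_b=\frac{a\cos\theta_x\cos\theta_y}{1+a\cos(\theta_x-\theta_y)},\qquad\chi'_b=\frac{a\sin\theta_x\sin\theta_y}{1+a\cos(\theta_x-\theta_y)}.$$
We extend any $\mu\in\GG$ by drawing the pairs $(u_b,v_b)$, independently given $\theta$, with density $W_b/w(\theta_x-\theta_y)$ relative to the uniform distribution. The extension is a Gibbs measure for the weights $W_b$.

Let $z=(z_i)$ be the collection of all variables of the three kinds $\phi_x$, $u_b$, $v_b$. We call $\phi_x$ \emph{linked} to $u_b$ and to $v_b$ if $x\in b$. This defines a connected graph, in which linked variables are of different kinds. For a cube $\Lambda$ let
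$$\varrho_\Lambda(z)\propto\sum_{\xi,\eta}\prod_{b\subset\Lambda}W_b$$
be the Lebesgue density of the variables in $\Lambda$ under free boundary conditions. Choose for each bond $b$, in a translation-covariant way, a plaquette containing it. For a linked pair $i,j$ involving $b$ put
$$K_{ij}(z)=\frac{a^4}{32}\prod_y(\sin\phi_y\cos\phi_y)^2,$$
where $y$ runs over the four corners of this plaquette.

\begin{lem}\label{Super}
We have $\partial_i\partial_j\log\varrho_\Lambda\geq0$ for all $i\neq j$. If $i,j$ are linked and their plaquette lies in $\Lambda$, then $\partial_i\partial_j\log\varrho_\Lambda\geq K_{ij}$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{Super}: }The chain rule writes $\partial_i\partial_j\log Z(A(z),B(z))$ as a sum over ordered pairs of edges $(e,f)$, where $\partial_i$ acts through $e$ and $\partial_j$ through $f$. Each $A_e$ is non-increasing and each $B_e$ is non-decreasing in every variable. So the terms with $e\neq f$ are non-negative by \eqref{second}. The term with $e=f$ is
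$$\partial_i\partial_j\log D,\qquad D=1+\lambda A_e(z)+\lambda'B_e(z),$$
where $\lambda=\av{\xi_e}'$ and $\lambda'=\av{\eta_e}'$ lie in $[0,1]$ and are treated as constants.

Let $e$ belong to $b=\{x,y\}$. Then $D=1+s\cos\phi_x\cos\phi_y+s'\sin\phi_x\sin\phi_y$ with $s,s'\geq0$, and
$$D^2\,\partial_{\phi_x}\partial_{\phi_y}\log D=ss'+s\sin\phi_x\sin\phi_y+s'\cos\phi_x\cos\phi_y\geq0.$$
If $e$ is the first edge of $b$, then
$$D^2\,\partial_{\phi_x}\partial_{u_b}\log D=\lambda a\cos\phi_y\bigl[(1+\lambda'B_e)\sin\phi_x+\lambda'\cos\phi_x\,\partial_{\phi_x}B_e\bigr]\geq\lambda a\sin\phi_x\cos\phi_y.$$
Let $x',y'$ be the other corners of the plaquette. The variable $\xi_e$ is the product of $\xi_f$ over the other three sides. So Lemma \ref{Signs}, applied with the second edge of each side, gives
$$\lambda\geq(a/2)^3\cos\phi_x\cos\phi_y\cos^2\phi_{x'}\cos^2\phi_{y'}$$
when the plaquette lies in $\Lambda$. Since $D\leq2$, the term is then at least $K_{ij}$. The pair $(\phi_x,v_b)$ on the second edge is symmetric to this case. All other terms with $e=f$ vanish.\Cox

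\subsection{Comparison of two phases}

We compare two phases through their coordinatewise maximum and minimum under the Knothe coupling. Transport and entropy arguments of this type prove the four functions theorem, see \cite{GRST,HKS,MMR}. The idea that two minimizers of the free energy cannot cross is familiar from random surfaces \cite{Sh05}.

\begin{lem}\label{Compare}
Let $\mu,\tilde\mu$ be pure phases of the rotator model with $\mu(\cos2\theta_0)=\tilde\mu(\cos2\theta_0)$. Then $\tilde\mu$ is the image of $\mu$ under one of the four maps $\theta\mapsto\pm\theta$, $\theta\mapsto\pi\pm\theta$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{Compare}: }Let $X$ and $Y$ have the laws of the variables $z$ in a cube $\Lambda$ under the extensions of $\mu$ and $\tilde\mu$. By \eqref{marginal}, their densities are continuous and lie between $e^{-C|\partial\Lambda|}\varrho_\Lambda$ and $e^{C|\partial\Lambda|}\varrho_\Lambda$. The same holds for the joint densities including the signs. In this proof $C$ does not depend on $\Lambda$ or on the parameter $\eps$ below.

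\medskip\noindent\textit{Step 1: A small deformation has quadratic cost.} Fix one of the three kinds of variables, let $[l,r]$ be its range, and put $\zeta(s)=(s-l)(r-s)$. Let $X^\eps$ be obtained from $X$ by replacing each coordinate $X_i$ of this kind by $X_i+\eps\zeta(X_i)$. For small $\eps>0$ this is an increasing diffeomorphism of $[l,r]$. Identifying random vectors with their laws, we claim that
\begin{equation}\label{cost}
S(X^\eps|\varrho_\Lambda)\leq C\eps^2|\Lambda|+C|\partial\Lambda|.
\end{equation}
Including the signs, which we leave unchanged, can only increase the relative entropy. A change of variables then bounds it by
$$C|\partial\Lambda|+\E\Bigl[\sum_{b\subset\Lambda}\log\frac{W_b(X,\xi,\eta)}{W_b(X^\eps,\xi,\eta)}-\sum_i\log\bigl(1+\eps\zeta'(X_i)\bigr)\Bigr],$$
where $i$ runs over the deformed coordinates. The functions $\log W_b$ are smooth in $z$, so the expectation equals
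$$-\eps\sum_i\E\Bigl[\zeta(X_i)\,\partial_i\sum_{b\subset\Lambda}\log W_b+\zeta'(X_i)\Bigr]+O(\eps^2|\Lambda|).$$
Unless $i$ is a site of $\partial\Lambda$, the conditional density of $X_i$ given all other variables is proportional to $\prod_{b\subset\Lambda}W_b$. The $i$-th term then vanishes by integration by parts, as $\zeta(l)=\zeta(r)=0$. This proves \eqref{cost}.

\medskip\noindent\textit{Step 2: The coupling.} Enumerate the coordinates and take independent uniform variables $U_i\in[0,1]$. Let $X_i$ be the $U_i$-quantile of its conditional law given $X_1,\dots,X_{i-1}$. Construct $Y$ in the same way from the same $U_i$.

Each of the four vectors $V=X^\eps,\ Y,\ X^\eps\vee Y,\ X^\eps\wedge Y$ has the following structure. The coordinate $V_i$ is a function of $U_1,\dots,U_i$, and as a function of $U_i$ it is an increasing bi-Lipschitz bijection onto the range of $z_i$. So the conditional density of $V_i$ given the earlier coordinates, evaluated at $V_i$, is $(\partial V_i/\partial U_i)^{-1}$. Hence
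$$S(V|\varrho_\Lambda)=-\sum_i\E\log\frac{\partial V_i}{\partial U_i}-\E\log\varrho_\Lambda(V).$$
Almost everywhere, the derivatives of the maximum and the minimum of two Lipschitz functions are the derivatives of these two functions, in some order. Since the relative entropies of $X^\eps\vee Y$ and $X^\eps\wedge Y$ are non-negative, we obtain
\begin{equation}\label{defect}
\E\log\frac{\varrho_\Lambda(X^\eps\vee Y)\varrho_\Lambda(X^\eps\wedge Y)}{\varrho_\Lambda(X^\eps)\varrho_\Lambda(Y)}\leq S(X^\eps|\varrho_\Lambda)+S(Y|\varrho_\Lambda)\leq C\eps^2|\Lambda|+C|\partial\Lambda|.
\end{equation}
With $M=X^\eps\wedge Y$ and $D=X^\eps-Y$, the logarithm on the left equals
$$\sum_{i\neq j}D_i^+D_j^-\int_0^1\!\!\int_0^1\partial_i\partial_j\log\varrho_\Lambda(M+sD^++s'D^-)\,ds\,ds'.$$
By Lemma \ref{Super} all terms are non-negative. The term of a linked pair whose plaquette lies in $\Lambda$ is at least $D_i^+D_j^-\underline K_{ij}(X^\eps,Y)$, where $\underline K_{ij}(X^\eps,Y)$ is the minimum of $K_{ij}$ between $X^\eps\wedge Y$ and $X^\eps\vee Y$. The function $\underline K_{ij}$ is local and continuous, and it is positive when all coordinates are in the interior of their ranges.

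\medskip\noindent\textit{Step 3: The infinite-volume limit.} Extend $(X,Y)$ arbitrarily outside $\Lambda$ and view it from a uniformly chosen site of $\Lambda$. Let $\QQ$ be a limit point of these laws as $\Lambda\uparrow\Z^d$. It is a translation-invariant coupling of the laws of $z$ under $\mu$ and $\tilde\mu$, and it does not depend on the deformation.

Let $i,j$ be linked, and deform the kind to which $i$ belongs. Dividing \eqref{defect} by $|\Lambda|$ and passing to the limit gives
$$\QQ\bigl[(X_i+\eps\zeta(X_i)-Y_i)^+(Y_j-X_j)^+\underline K_{ij}(X^\eps,Y)\bigr]\leq C\eps^2.$$
We restrict to $\{X_i\geq Y_i\}$, divide by $\eps$ and let $\eps\downarrow0$. This yields
$$\QQ\bigl[1_{X_i\geq Y_i}\,\zeta(X_i)(Y_j-X_j)^+\underline K_{ij}(X,Y)\bigr]=0.$$
Almost surely no coordinate is at an endpoint of its range. So $X_i\geq Y_i$ implies $X_j\geq Y_j$ almost surely. The same holds with $X$ and $Y$ exchanged. By connectedness, almost surely either $X>Y$ in all coordinates, or $X<Y$ in all coordinates, or $X=Y$.

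Let $E$ be one of the first two events, and let $\phi^X,\phi^Y$ be the site variables of $X,Y$. The event $E$ is translation-invariant and $\mu,\tilde\mu$ are ergodic. So the ergodic theorem gives
$$\QQ\bigl[1_E(\cos2\phi_0^X-\cos2\phi_0^Y)\bigr]=\QQ(E)\bigl(\mu(\cos2\theta_0)-\tilde\mu(\cos2\theta_0)\bigr)=0.$$
The integrand has a strict sign on $E$. Hence $\QQ(E)=0$, and $z$ has the same law under $\mu$ and $\tilde\mu$.

\medskip\noindent\textit{Step 4: Recovering the signs.} By \eqref{Wb}, given $\theta$ all bond variables are independent, and $u_b,v_b$ have means $-\delta^2\chi_b/3$ and $\delta^2\chi'_b/3$. Therefore $\mu$ and $\tilde\mu$ give the same conditional expectation, given $\phi$, to every product $\prod_{b\in I}\chi_b\prod_{b\in I'}\chi'_b$ over finite sets of bonds $I,I'$.

For almost every $\phi$, the functions $1,\chi_b,\chi'_b,\chi_b\chi'_b$ form a basis of the functions of $(\xi_b,\eta_b)\in\{\pm1\}^2$. Indeed, multiply them by $1+a\cos(\theta_x-\theta_y)$. Then the first three span the same space as $1,\xi_b,\eta_b$, which is the orthogonal complement of $\xi_b\eta_b$. The fourth becomes $\xi_b\eta_b$ times a positive function, so it is not in this space.

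Hence $(\phi,(\xi_b,\eta_b)_b)$ has the same law under $\mu$ and $\tilde\mu$. These variables determine $\theta$ up to the four maps in the statement. So $\mu$ and $\tilde\mu$ have the same average over the four maps, and uniqueness of the ergodic decomposition finishes the proof.\Cox

\begin{lem}\label{Orbit}
The pure phases of the rotator model are the rotations of one pure phase $\mu_0$ with $m=\mu_0(e^{i\theta_0})\geq0$. If $m=0$, then $\mu_0$ is rotation-invariant. The measure $\bar\mu=\int R_\psi\mu_0\,\alpha(d\psi)$ is invariant under all lattice symmetries. It is the limit of the Gibbs distributions on any sequence of tori $\Z^d/\Gamma$ whose shortest period tends to infinity.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{Orbit}: }Every pure phase can be rotated so that $\cos2\theta_0$ has mean zero. By Lemma \ref{Compare}, the pure phases therefore form a single orbit of the group $O(2)$ of rotations and reflections of the spins. Choose $\mu_0$ in this orbit with $m=\mu_0(e^{i\theta_0})\geq0$. Then $\bar\mu=\int_{O(2)}R\mu_0\,dR$ is the only $O(2)$-invariant element of $\GG_\ti$. Images of $\bar\mu$ under lattice symmetries and limit points of torus measures are such elements, so they equal $\bar\mu$. It remains to prove the first two assertions.

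Let $m>0$. The function $\psi\mapsto R_\psi\mu_0(\cos2\theta_0)$ has the form $r\cos(2\psi+\psi_0)$. So it takes equal values at two angles with $\psi'-\psi\notin\pi\Z$. One of the four maps of Lemma \ref{Compare} sends $R_\psi\mu_0$ to $R_{\psi'}\mu_0$. Comparing magnetizations shows that it is a reflection. Hence the $O(2)$-orbit of $\mu_0$ consists of rotations of $\mu_0$.

Let $m=0$. For bounded local $F$, the ergodic theorem gives
\begin{equation}\label{cesaro}
\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\sum_{x\in\Lambda}\bar\mu(\overline F\;\tau_xF)=\int_{O(2)}|R\mu_0(F)|^2\,dR.
\end{equation}
Let $F$ be real and continuous, depend on the spins in a finite set $\Delta$, and satisfy $|F|\leq1$ and $F(-\theta)=-F(\theta)$. On a torus, condition on $\phi$ and use the representation from the proof of Lemma \ref{Signs}, with all $u_b=v_b=0$. Write $y\leftrightarrow y'$ if two sites are connected in $\{\kappa=1\}$. If $\Delta$ is not connected to $\Delta+x$, flipping $\eta$ on the clusters meeting $\Delta$ reverses the sign of $F\,\tau_xF$. Hence
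$$|\E[F\,\tau_xF]|\leq\sum_{y,y'\in\Delta}\mathbb P(y\leftrightarrow y'+x).$$
Also $\E[\sin\theta_y\sin\theta_{y'}]=\E[\sin\phi_y\sin\phi_{y'}1_{y\leftrightarrow y'}]$, and each spin is uniformly distributed. So for $\eps\in(0,1)$,
$$\mathbb P(y\leftrightarrow y')\leq\eps^{-2}\E[\sin\theta_y\sin\theta_{y'}]+2\eps.$$
Combine the two bounds, pass to $\bar\mu$ and average over $x$. By \eqref{cesaro} and $m=0$, the sine correlations average to zero. Letting $\eps\downarrow0$ shows that $R\mu_0(F)=0$ for almost all $R$, and by continuity for all $R$. Thus every rotation of $\mu_0$ is invariant under $\theta\mapsto-\theta$. So $\mu_0$ is invariant under all reflections, and hence under $O(2)$.\Cox

\subsection{Magnetization via reflection positivity}

We derive an infrared bound from reflections in coordinate and diagonal hyperplanes. The combined use of the two corresponding spectral representations follows an idea of Aizenman and Duminil-Copin \cite{AD21}.

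\begin{lem}\label{LRO}
For $d\geq3$ and $1\leq\beta<n$ we have $1-m^2\leq C_d\,\beta^{-1}\log(2\beta)$, where $C_d$ depends only on $d$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{LRO}: }Write $\bar\mu(e^{i(\theta_x-\theta_0)})=\int e^{ik\cdot x}\varsigma(dk)$ with a probability measure $\varsigma$ on $(S^1)^d$. It has the symmetries of the lattice, and $\varsigma(\{0\})=m^2$ by \eqref{cesaro}. Let $\ee_1,\dots,\ee_d$ be the unit vectors and put
$$\mathcal E=\bar\mu(1-\cos(\theta_0-\theta_{\ee_1}))=\int(1-\cos k_1)\,\varsigma(dk).$$
Let $\tilde\varsigma$ be the sum of the translates of $\varsigma$ by the elements of $\{0,\pi\}^d$. Put $\vv_1=\ee_1$ and $\vv_j=\ee_1-\ee_j$ for $j\geq2$.

\medskip\noindent\textit{Step 1: A translation inequality.} We claim that for $\vv\in\{\vv_1,\dots,\vv_d\}$, all Borel sets $E$ and all $s\in\R$,
\begin{equation}\label{shift}
\int_E\sin^2(k\cdot\vv)\,\tilde\varsigma(dk)\leq4\,\tilde\varsigma(E+s\vv).
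\end{equation}
Let $r$ be the reflection in $\vv^\perp$ and let $\mathbb H=\Z^d\cap\vv^\perp$. Consider the torus with period lattice $2N|\vv|^{-2}\Z\vv\oplus2N\mathbb H$. The height $x\cdot\vv$ is defined modulo $2N$ and changes by at most one along a bond. The layers of height $0$ and $N$ are fixed pointwise by $r$ and separate the torus into two mirror halves. Given the spins on these layers, the two halves are independent and have the same law. In the limit $N\to\infty$ this gives $\bar\mu(\overline{F\circ r}\,F)\geq0$ for continuous local $F$ which depend on sites with $x\cdot\vv\geq0$.

Let $\Pi(k)=\sum_{y\in\mathbb H}\Pi_ye^{ik\cdot y}$ be a trigonometric polynomial and put
$$M_j=\int e^{ijk\cdot\vv}|\Pi(k)|^2\,\varsigma(dk).$$
This sequence is bounded, real and even. Taking $F=\sum_{j\geq0}b_j\sum_y\Pi_ye^{i\theta_{y+j\vv}}$ shows that the matrix $(M_{j+l})_{j,l\geq0}$ is positive semidefinite. By Hamburger's theorem and boundedness, $M_j$ is the $|j|$-th moment of a positive measure on $[-1,1]$. So the image of $|\Pi|^2\varsigma$ under $k\mapsto k\cdot\vv$ is a positive mixture of point masses at $0$ and $\pi$ and of Poisson kernels
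$$\frac{1-\lambda^2}{1-2\lambda\cos\psi+\lambda^2}\,\alpha(d\psi),\qquad|\lambda|<1.$$
The denominator lies between $\sin^2\psi$ and $4$. Since $\Pi(k-s\vv)=\Pi(k)$, it follows that
\begin{equation}\label{shift2}
\int f(k)\sin^2(k\cdot\vv)\,\varsigma(dk)\leq4\int f(k-s\vv)\,\varsigma(dk)
\end{equation}
whenever $f(k)=\varphi(k\cdot\vv)|\Pi(k)|^2$ with $\varphi\geq0$ continuous.

Let $y_2,\dots,y_d$ be a basis of $\mathbb H$. The lattice $\Z\vv\oplus\mathbb H$ contains $2\Z^d$. So a continuous $f\geq0$ which is $\pi$-periodic in every coordinate is a continuous function of the angles $k\cdot\vv,k\cdot y_2,\dots,k\cdot y_d$. Convolution with Fej\'er kernels in these angles shows that it is a uniform limit of sums of functions of the above form. Hence \eqref{shift2} holds for all such $f$. Applied to periodizations of non-negative continuous functions, this gives \eqref{shift}.

\medskip\noindent\textit{Step 2: The infrared bound.} Let $r_0=1/(4d)$ and $E\subset B=[-r_0,r_0]^d$. For $s\in[0,r_0]^d$, translate $E$ successively by $(\frac\pi2+s_1)\vv_1,s_2\vv_2,\dots,s_d\vv_d$. From the first move on, the set stays in
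$$B'=\{k:|k_1-\tfrac\pi2|\leq(d+1)r_0,\ |k_j|\leq2r_0\text{ for }j\geq2\},$$
where $\sin^2(k\cdot\vv_j)\geq\frac12$ for all $j$. Using \eqref{shift} for each move gives
$$\int_E\sin^2k_1\,\varsigma(dk)\leq8^d\,\tilde\varsigma\Bigl(E+\frac\pi2\ee_1+\sum_js_j\vv_j\Bigr).$$
The vectors $\vv_j$ have determinant $\pm1$. So averaging over $s$ bounds the left side by $(8/r_0)^d\,|E|\,\tilde\varsigma(B')$, where $|E|$ is the Lebesgue measure of $E$. The translates of $B'$ by $\{0,\pi\}^d$ are disjoint, so $\tilde\varsigma(B')\leq2\int\sin^2k_1\,d\varsigma\leq4\mathcal E$. The same bound holds for the other coordinates. Hence
$$\varsigma(dk)\leq C_d\,\mathcal E\,|k|^{-2}dk\qquad\text{on }B\setminus\{0\}.$$
Also $\varsigma(B^c)\leq d\,\mathcal E/(1-\cos r_0)$. For $d\geq3$ we conclude that $1-m^2\leq C_d\,\mathcal E$.

\medskip\noindent\textit{Step 3: The energy.} From $w(\theta)/w(0)=\bigl(1-\frac a{1+a}(1-\cos\theta)\bigr)^n$ we get
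$$1-\beta\theta^2/2\leq w(\theta)/w(0)\leq e^{-\beta(1-\cos\theta)/2}.$$
Let $Z$ be the partition function for the weights $w/w(0)$ on a cubic torus with $V$ sites. Restricting all spins to one arc of length $\beta^{-1/2}$ gives $Z\geq(2^{d+1}\pi\sqrt\beta)^{-V}$. By Jensen's inequality, with sums over bonds,
$$\frac\beta2\,\E\sum\bigl(1-\cos(\theta_x-\theta_y)\bigr)\leq\log\E\exp\Bigl(\frac\beta2\sum\bigl(1-\cos(\theta_x-\theta_y)\bigr)\Bigr)\leq-\log Z.$$
In the limit, $\mathcal E\leq\frac2{d\beta}\log(2^{d+1}\pi\sqrt\beta)$.\Cox

\subsection{The discrete models}

\textbf{Proof of Theorem \ref{Phases}: }By Proposition \ref{Sampling}, $T$ is an affine bijection from $\GG_\ti$ to $\GG'_\ti$. It preserves the expectations of $e^{i\theta_0}$ and $\sin\theta_0\sin\theta_x$. So Lemmas \ref{Orbit} and \ref{LRO} give all assertions except the one for $d=2$ and the divergence of the sum.

For these we use Mermin's argument \cite{Me67}. Let $f:\Z^d\to\R$ have finite support. Put $V=-\log w$ and
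$$D_f=\sum_xf_x\partial_{\theta_x},\qquad Y_f=\sum_{\{x,y\}}(f_x-f_y)V'(\theta_x-\theta_y).$$
Integration by parts gives $\mu_0(D_fF)=\mu_0(FY_f)$ for smooth local $F$. In particular $\mu_0(Y_f^2)=\mu_0(D_fY_f)\leq\|V''\|_\infty\|\nabla f\|_2^2$, and therefore
$$\mu_0(D_fF)^2\leq\|V''\|_\infty\,\mu_0(F^2)\,\|\nabla f\|_2^2.$$
For $F=\sin\theta_0$ the left side is $m^2f_0^2$, and recurrence of $\Z^2$ gives $m=0$ for $d=2$. For $F=\sum_xf_x\sin\theta_x$ we get
$$m^2\|f\|_2^2\leq\|V''\|_\infty\|\nabla f\|_2^2\sum_x|\mu_0(\sin\theta_0\sin\theta_x)|.$$
Since $\|\nabla f\|_2/\|f\|_2$ can be arbitrarily small, the sum diverges if $m>0$.\Cox

\noindent\textbf{Proof of Theorem \ref{LowT}: }Fix $n\geq2$ with $n\tanh\frac12\geq\beta_0(d)$. We first construct an exact family with rational cosines and sines. A non-zero real trigonometric polynomial without constant term takes both signs. So the origin is an interior point of the convex hull of the curve $\theta\mapsto(\cos k\theta,\sin k\theta)_{1\leq k\leq4dn}$. The angles with rational cosine and sine are dense, so the origin is a convex combination of finitely many points of the curve with such angles. These points are rational, so the coefficients can be taken rational. Repeating the angles accordingly gives an exact family $(\vartheta_s)_{s\in\cA}$.

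Choose an integer $N\geq1$ such that $N_{ss'}=N(1+\cos(\vartheta_s-\vartheta_{s'}))/2$ is an integer for all $s,s'$. Give each bond $b$ labels $\ell_{b,1},\dots,\ell_{b,n}\in\{1,\dots,N\}$, and define
$$H=\sum_{b=\{x,y\}}\sum_{j=1}^n1\{\ell_{b,j}>N_{\sigma_x\sigma_y}\}.$$
If the labels of the bonds $\{x,x+\ee_i\}$ are stored at $x$, this is a nearest-neighbor pair Hamiltonian with spin space $\cA\times\{1,\dots,N\}^{dn}$.

At inverse temperature $\gamma$, the labels are independent given $\sigma$. Summing over one of them gives the weight
$$N_{ss'}+e^{-\gamma}(N-N_{ss'})=\tfrac N2(1+e^{-\gamma})\bigl(1+\tanh(\gamma/2)\cos(\vartheta_s-\vartheta_{s'})\bigr).$$
So forgetting the labels is an affine homeomorphism, commuting with translations, from the Gibbs measures of $\gamma H$ onto $\GG'$ with $\beta=n\tanh(\gamma/2)$. Its inverse draws the labels from their conditional law. For $\gamma\geq1$ we have $\beta_0(d)\leq\beta<n$, and Theorem \ref{Phases} applies.\Cox

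\section{Rotation dynamics}\label{SecDynamics}

From now on $\cA=\Z_q$ and $n=\lfloor(q-1)/(4d)\rfloor$. The constants $c,C>0$ and those implicit in $O(\cdot)$ depend only on $d$ and $\beta$.

\subsection{The jump rates}

\textbf{Proof of Proposition \ref{Rates}: }Take $q$ so large that $n\geq\max(2,2\beta)$. Then $a\leq\frac12$, so $e^{-4d\beta}\leq g_x\leq e^{2d\beta}$ on $S^1$. In the strip $|\operatorname{Im}s|\leq1$ we have $|g_x(s)|\leq e^{2d\beta\cosh1}$, and hence $|\hat g_x(k)|\leq Ce^{-|k|}$. For $|k|\leq2dn$ we have $|kh/2|<\pi/2$, and $|y/\sin y-1|\leq y^2$ for $|y|\leq\pi/2$. Therefore
$$J_x=g_x\,(1+O(h^2)),$$
which is positive for large $q$.

The function $\log w$ has a second derivative bounded by $C$, and
$$(\log w)'(\theta)=-\frac{\beta\sin\theta}{1+a\cos\theta}=-\beta\sin\theta+O(h).$$
By Taylor's formula, both $\log(c_x^\pm/p_\pm)$ and $\log(\bar c_x^\pm/p_\pm)$ are equal to
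\begin{equation}\label{expansion}
\mp\frac{\beta h}2\sum_{y\sim x}\sin(\sigma_x-\sigma_y)+O(h^2).
\end{equation}
This proves the claim for $q_0$ large enough.\Cox

\subsection{Closed orbit and equivariance of the sampling map}

The definition of $J_x$ gives $J_x(s+h/2)-J_x(s-h/2)=hg_x'(s)$. Fix all spins other than $\sigma_x$, and regard an observable $f$ as a function of $\sigma_x=s$. Summation by parts yields
\begin{equation}\label{key}
\begin{split}
\sum_{s\in\Z_q}g_x(s)L_xf(s)&=(p_+-p_-)\sum_{s\in\Z_q}f(s)\bigl[J_x(s-h/2)-J_x(s+h/2)\bigr]\\
&=-\omega\sum_{s\in\Z_q}g'_x(s)f(s).
\end{split}
\end{equation}

\noindent\textbf{Proof of Theorem \ref{Equivariance}: }Let $f$ depend on the spins in a finite set $\Delta$, and let $\Lambda$ contain $\Delta$ and its neighbors. The marginal density of $R_\psi\mu$ is $\rho_\Lambda^\mu((\theta_x-\psi)_{x\in\Lambda})$. So
$$\frac d{dt}\Big|_{t=0}TR_{\omega t}\mu(f)=-\omega\sum_{x\in\Lambda}q^{-|\Lambda|}\sum_{\sigma_\Lambda}f(\sigma)\,\partial_{\theta_x}\rho_\Lambda^\mu(\sigma_\Lambda).$$
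For $x\notin\Delta$ the sum over $\sigma_x$ vanishes by exactness. For $x\in\Delta$, the density $\rho_\Lambda^\mu$ is $g_x(\theta_x)$ times a function which does not depend on $\theta_x$. By \eqref{key}, the contribution of $x$ is then $T\mu(L_xf)$.

Applying this to all rotations of $\mu$, we see that $\nu^t=TR_{\omega t}\mu$ satisfies
$$\nu^t(f)=\nu^0(f)+\int_0^t\nu^s(Lf)\,ds$$
for local $f$. The rates are bounded and of finite range, so the local functions are a core for the generator \cite[Chapter I]{Li85}. The identity therefore extends to its domain. For $f$ in the domain, $s\mapsto\nu^s(P_{t-s}f)$ then has derivative zero on $[0,t]$. This gives $\nu^t=\nu^0P_t$.\Cox

\section{Properties of the flow}\label{SecFlow}

By a change of the time scale we assume in this section that $p_+=1$.

\subsection{Attractivity via free energy}

We use Holley's free energy method \cite{Ho71}. General versions for irreversible systems can be found in \cite{JK19}. We give a direct argument, which also allows a perturbation of the rates and has constants independent of $q$.

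Let $\pi_\Lambda$ be the Gibbs distribution of the discrete model in a cube $\Lambda$ with free boundary conditions. For translation-invariant $\nu$ put
$$\Psi(\nu)=\limsup_{\Lambda\uparrow\Z^d}|\Lambda|^{-1}S(\nu_\Lambda|\pi_\Lambda)<\infty.$$
For a finite set $\Delta$ containing $0$ and its neighbors put
$$I_\Delta(\nu)=\sum_{\sigma_\Delta}\Bigl(\sqrt{u(\sigma_\Delta^{0,+})}-\sqrt{u(\sigma_\Delta)}\Bigr)^2,\qquad u(\sigma_\Delta)=\frac{\nu(\sigma_\Delta)}{g_0(\sigma_0)}.$$
By the Cauchy--Schwarz inequality, $I_\Delta$ is non-decreasing in $\Delta$.

\begin{lem}\label{Entropy}
Let $\tilde c_x^\pm$ be translation-invariant nearest-neighbor rates with $|\tilde c_x^\pm/c_x^\pm-1|\leq\eps\leq\frac12$. Let $\nu^t$ be the law at time $t$ of the corresponding process, started from a translation-invariant measure $\nu$. Then for all $\Delta$ and $t$,
$$\int_0^tI_\Delta(\nu^s)\,ds\leq C\bigl(\Psi(\nu)+\eps^2t\bigr).$$
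\end{lem}

\noindent\textbf{Proof of Lemma \ref{Entropy}: }For $t>0$ all cylinders have positive probability, since the rates are bounded above and below. Put $r=\nu^t(\sigma_\Lambda)/\pi_\Lambda(\sigma_\Lambda)$ and $r^{x,\pm}(\sigma)=r(\sigma^{x,\pm})$. Then
$$\frac d{dt}S(\nu^t_\Lambda|\pi_\Lambda)=\sum_{x\in\Lambda}\sum_\pm\nu^t\Bigl(\tilde c_x^\pm\log\frac{r^{x,\pm}}r\Bigr).$$
For $x\in\partial\Lambda$ we use $\log y\leq y$. This bounds the term by $C\pi_\Lambda(r^{x,\pm})\leq C$, since changing one spin changes $\pi_\Lambda$ by a bounded factor.

For the other sites we use $\log y\leq2(\sqrt y-1)$. With $D_\pm=\sqrt{r^{x,\pm}}-\sqrt r$ we have
$$2\sqrt rD_\pm=r^{x,\pm}-r-D_\pm^2,\qquad2\eps\sqrt r|D_\pm|\leq\tfrac12D_\pm^2+2\eps^2r.$$
So the contribution of $x$ is at most
$$\sum_\pm\pi_\Lambda\bigl(2\tilde c_x^\pm\sqrt rD_\pm\bigr)\leq\pi_\Lambda(L_xr)-\frac12\sum_\pm\pi_\Lambda(c_x^\pm D_\pm^2)+C\eps^2.$$
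By \eqref{key},
$$\pi_\Lambda(L_xr)=-\omega\sum_{y\sim x}\nu^t\bigl((\log w)'(\sigma_x-\sigma_y)\bigr)=0,$$
because $(\log w)'$ is odd and the terms of opposite neighbors cancel by translation invariance. Further, $\pi_\Lambda$ is $g_x(\sigma_x)$ times a function which does not depend on $\sigma_x$, and $J_x\geq c$. Hence $\pi_\Lambda(c_x^+D_+^2)\geq cI_{\Lambda-x}(\nu^t)$. Altogether,
$$\frac d{dt}S(\nu_\Lambda^t|\pi_\Lambda)\leq C|\partial\Lambda|+C\eps^2|\Lambda|-c\,|\{x:x+\Delta\subset\Lambda\}|\,I_\Delta(\nu^t).$$
Integrate in time, use $S\geq0$, divide by $|\Lambda|$ and let $\Lambda\uparrow\Z^d$.\Cox

\noindent\textbf{Proof of Theorem \ref{Attract}: }By Lemma \ref{Entropy} with $\eps=0$, the function $t\mapsto I_\Delta(\nu P_t)$ is integrable on $[0,\infty)$. It is uniformly continuous, since cylinder probabilities are Lipschitz in $t$. So it tends to zero, and every limit point $\nu^*$ satisfies $I_\Delta(\nu^*)=0$ for all $\Delta$.

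This means that $\nu^*(\sigma_\Delta)/g_0(\sigma_0)$ does not depend on $\sigma_0$, which is the DLR equation at the origin. By translation invariance it holds at every site. Since the weights are positive, $\nu^*\in\GG'_\ti$ by \cite[Theorem 1.33]{Ge11}.

In particular, a translation-invariant stationary measure has the form $T\mu$ with $\mu\in\GG_\ti$. By Theorem \ref{Equivariance} and $\omega>0$, such a measure is stationary if and only if $\mu$ is rotation-invariant. By Lemma \ref{Orbit} this means $\mu=\bar\mu$, and $T\bar\mu=\bar\nu$.\Cox

\noindent\textbf{Proof of Theorem \ref{Main}: }Take $\beta_0$ from Theorem \ref{Phases} and $q_0$ from Proposition \ref{Rates}, which also gives the comparison of the rates. The first two statements follow from Theorems \ref{Phases} and \ref{Equivariance} and from $\log w=\beta\cos+O(q^{-1})$. The last two follow from Theorem \ref{Attract}.\Cox

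\subsection{The uncorrected rates}

\textbf{Proof of Theorem \ref{Uncorrected}: }Write $\nu^t=\nu\bar P_t$.

\medskip\noindent\textit{First statement.} The marginal of $\nu$ in $\Lambda$ is within a factor $e^{C|\partial\Lambda|}$ of the free Gibbs distribution of the cosine model. Since $\log w=\beta\cos+O(h)$, this gives $\Psi(\nu)\leq Ch$. Let $\Delta$ consist of $0$ and its neighbors. By Proposition \ref{Rates} and Lemma \ref{Entropy},
\begin{equation}\label{Ibound}
\int_0^tI_\Delta(\nu^s)\,ds\leq C(h+h^4t).
\end{equation}

Put $\Theta=Le^{i\sigma_0}-i\omega e^{i\sigma_0}$. By \eqref{expansion} we have $c_0^\pm=p_\pm(1+O(h))$, so $\Theta=O(h^2)$. By \eqref{key} and exactness,
$$\sum_{s\in\Z_q}g_0(s)\Theta(s)=-\omega\sum_{s\in\Z_q}\bigl(g_0(s)e^{is}\bigr)'=0.$$
Thus in $\nu^t(\Theta)=\sum_{\sigma_\Delta}u\,g_0\Theta$ we may subtract from $u$ its value at $\sigma_0=0$. The difference is bounded by the total variation of $u$ around the cycle $\Z_q$. Together with the Cauchy--Schwarz inequality and $\sum u\leq C$, this gives
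$$|\nu^t(\Theta)|\leq Cqh^2\sum_{\sigma_\Delta}\bigl|u(\sigma_\Delta^{0,+})-u(\sigma_\Delta)\bigr|\leq Ch\sqrt{I_\Delta(\nu^t)}.$$

Replacing $c_0^\pm$ by $\bar c_0^\pm$ changes $Le^{i\sigma_0}$ by $O(h^3)$. So $M(t)=\nu^t(e^{i\sigma_0})$ satisfies
$$|M'(t)-i\omega M(t)|\leq Ch\sqrt{I_\Delta(\nu^t)}+Ch^3.$$
Integrating and using \eqref{Ibound}, we get $|M(t)-e^{i\omega t}M(0)|\leq C(\sqrt{h^3t}+h^3t)$. The left side is at most $2$, so the last term can be dropped after increasing $C$.

\medskip\noindent\textit{Second statement.} Put $b_\pm(s)=\exp\bigl(\frac\beta2[\cos(s\pm h)-\cos s]\bigr)$ and
$$\ell_x(\sigma)=(p_+-p_-)\Bigl(\prod_{y\sim x}b_-(\sigma_x-\sigma_y)-\prod_{y\sim x}b_+(\sigma_x-\sigma_y)\Bigr).$$
Suppose that $\nu^t$ is a Gibbs measure of the cosine model for all $t$ in an open interval. Let $\bar L_x$ be the single-site generator with rates \eqref{MSrates}. The DLR equation at $x$ gives $\nu^t(\bar L_xf)=\nu^t(f\ell_x)$. So for $\Lambda=\{-3,\dots,3\}^d$,
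$$\frac d{dt}\log\nu^t(\sigma_\Lambda)=\sum_{x\in\Lambda\setminus\partial\Lambda}\ell_x(\sigma)+\sum_{x\in\partial\Lambda}\nu^t(\ell_x|\sigma_\Lambda).$$
By the Gibbs property, neither the left side nor the last sum depends on the spins at $\ee_1$, $-\ee_1$ and $\ee_2$.

Set all other spins to $0$, and take the mixed difference in these three spins between the values $-h$ and $0$. Only $\ell_0$ depends on all three. With $b=b_+(0)=b_-(0)$ we obtain
$$0=b^{2d-3}\bigl[(b_-(h)-b)^3-(b_+(h)-b)^3\bigr].$$
Hence $b_+(h)=b_-(h)$, that is, $\cos2h=1$. This is false for $q\geq3$.\Cox

\end{document}
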